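\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\cA{\mathcal A}\def\cE{\mathcal E}\def\cF{\mathcal F}\def\cG{\mathcal G}
\def\cO{\mathcal O}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\eps{\varepsilon}\def\p{\partial}\def\db{\bar\partial}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exa}[Thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[On Levi-flat chains with prescribed boundary]{On Levi-flat chains with prescribed boundary, without ellipticity or convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S\subset\C^n$, $n\ge4$, be a compact oriented smooth submanifold of real codimension $2$ whose complex points form a finite set or, more generally, a set of zero length. We prove that $S$ bounds a Levi-flat chain if and only if it has no open CR orbit. The chain is unique and has finite volume and finitely many singular points. Thus for $n\ge4$ the existence theorem of Dolbeault, Tomassini and Zaitsev needs neither flatness nor ellipticity of the complex points, nor that there be any, and $S$ may contain complex submanifolds. No convexity or analyticity is assumed, and the CR orbits need not be closed. The main tool is an extension theorem of Rothstein type for Levi-flat hypersurfaces.
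\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\C^n$ be a compact $C^\infty$ submanifold of real codimension $2$, and let $\Sigma$ be the set of its complex points. For $n=2$, Levi-flat hypersurfaces with boundary $S$ are obtained under convexity assumptions by continuing the discs that Bishop attached near elliptic points \cite{Bi,BeG,BeK}. For $n\ge3$ there is an obstruction. The \emph{CR orbit} of a point of $S\setminus\Sigma$ consists of the points reached from it by piecewise smooth curves in $S\setminus\Sigma$ tangent to the complex tangent bundle $HS$. Every orbit has to lie in a leaf of the solution, so no orbit can be open.

Dolbeault, Tomassini and Zaitsev \cite[Theorem 1.3]{DTZ1} solved the problem for connected $S$ and $n\ge3$ under three local assumptions:
\begin{enumerate}
\item[(i)] no CR point of $S$ is minimal;
\item[(ii)] $\Sigma$ is nonempty and consists of flat elliptic points;
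\item[(iii)] no complex manifold of dimension $n-2$ lies in $S$.
\end{enumerate}
Then $S$ is a sphere, and the solution is the projection of a singular Levi-flat subvariety of $\R\times\C^n$. Its regularity was proved for graphs over strongly convex boundaries, away from the complex points, in \cite{DTZ2}. Fang, Huang, Yin and Zhou \cite{FHYZ} obtained a smooth solution when $S$ has two complex points, both elliptic, and lies in a strongly pseudoconvex boundary. Certain hyperbolic points were admitted by Dolbeault \cite{Do}, under compactness assumptions on the orbits, and by Lebl, Noell and Ravisankar \cite{LNR}, for real-analytic CR images of boundaries in $\C^{n-1}\times\R$. For the local real-analytic problem see \cite{HY,FH}.

In these global results the orbits lie in the level sets of a function, so that they can be filled one at a time as in \cite{HaL}. Without (ii) there may be no such function.

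\begin{Exa}
The hypersurface $H=\{z_1\ne0,\ u:=z_ne^{i\log|z_1|}\in\R\}$ is Levi-flat, with leaves $z_nz_1^i=ue^{-\arg z_1}=\mathrm{const}$. The manifold
$$S=H\cap\{(\log|z_1|)^2+|z_2|^2+\dots+|z_n|^2=1\}\cong \mathbb S^1\times \mathbb S^{2n-3}$$
is transversal to the leaves and so has no complex points. All its orbits except $\{u=0\}$ are noncompact and spiral towards that one.
\end{Exa}

As in \cite{DTZ1}, self-intersections have to be allowed. In our generality the pieces of a solution may also carry opposite signs.

\begin{Exa}\label{signs}
Let $D\subset\C^{n-1}_z\times\R_u$ be a bounded domain with smooth connected boundary on which $u$ has finitely many critical points. Suppose that $D$ equals $\{1<|z|<2\}$ for $|u|\le1$. Let $\gamma\subset\C$ be the graph of a bump function on $[-1,1]$, and replace the part $\{|z|=1\}\times[-1,1]$ of $\p D$ by $\{|z|=1\}\times\gamma$. The new manifold bounds $D+\{|z|<1\}\times([-1,1]-\gamma)$. Here two Levi-flat hypersurfaces merge and cancel.
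\end{Exa}

We therefore use the following analogue of holomorphic chains. Details are given in Section 2.

\begin{Def}\label{def}
A \emph{sheet} at $x\in\C^n$ is the germ at $x$ of the union of the hypersurfaces $V_t=\{F(\cdot,t)=0\}$ for small $t\in\R$, oriented by $t$. Here $F(z,t)$ is smooth and holomorphic in $z$, $F(x,0)=0\ne F_t(x,0)$, and $x$ is at most an isolated critical point of $F(\cdot,0)$. If it is critical, the sheet is \emph{singular}. A \emph{half-sheet} is a germ of a smooth oriented Levi-flat hypersurface with boundary, whose oriented boundary is $S$.

A \emph{Levi-flat cycle} on an open set $U$ is given near each point by a finite integer combination of sheets, and these combinations agree on overlaps as formal sums of germs. A \emph{Levi-flat chain with boundary $S$} is defined in the same way, with one half-sheet added near each point of $S\cap U$. The \emph{singular points} are those at which a singular sheet occurs.
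\end{Def}

The nonsingular sheets are the germs of smooth oriented Levi-flat hypersurfaces. A singular one is $\{\Im\sum z_j^2=0\}$. Our main result is the following.

\begin{Thm}\label{main}
Let $S\subset\C^n$, $n\ge4$, be a compact oriented smooth submanifold of real codimension $2$. Assume that $\Sigma$ has zero length (for instance, that it is finite or empty). Then the following are equivalent:
\begin{enumerate}
\item[(a)] no CR orbit of $S\setminus\Sigma$ is open;
\item[(b)] on $\C^n\setminus\Sigma$ there is a Levi-flat chain $M$ with boundary $S$ and bounded support.
\end{enumerate}
In this case $M$ is unique, has finite volume and finitely many singular points, and $dM=S$ in the sense of currents on all of $\C^n$.
\end{Thm}

The theorem applies to the spheres of \cite{DTZ1}, since (ii) makes $\Sigma$ finite, while (i) and (iii) imply (a) (see \S5.2). It requires nothing of the type of the complex points or of the topology of $S$. With no assumption at all on $\Sigma$ we have:

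\begin{Thm}\label{hull}
Let $S\subset\C^n$, $n\ge4$, be a compact oriented smooth submanifold of real codimension $2$, and let $P\supset\Sigma$ be compact and polynomially convex. On $\C^n\setminus P$ there is a Levi-flat chain with boundary $S$ and bounded support if and only if no CR orbit of $S\setminus P$ is open. This chain is unique.
\end{Thm}

The main step, carried out in Sections 3 and 4, is an analogue of Rothstein's extension theorem for analytic sets \cite{Ro}.

\begin{Thm}\label{ext}
Let $\rho$ be a smooth strictly plurisubharmonic function on a neighbourhood $U$ of $p\in\C^n$, $n\ge4$, with $\rho(p)=0$ and $d\rho(p)\ne0$. Every Levi-flat cycle on $U\cap\{\rho>0\}$ is, near $p$, the restriction of a unique germ of a Levi-flat cycle at $p$.
\end{Thm}

The difficulty is that the leaves are not known to be closed near $p$. We prove that they are by studying the distance between two points of a leaf. This is modelled on the connectedness theorems of Frankel \cite{Fr} and Fulton and Hansen \cite{FuH}; see also \cite{NW}. In Section 5 we construct half-sheets and glue them by means of Theorem \ref{ext}. For a single maximally complex manifold, a strip followed by Rothstein's theorem was used in \cite{Ba}. In Section 6 we construct a local solution of bounded slope at each complex point and estimate its volume.

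Two cases are not settled here. We have no volume bound when $\Sigma$ is large, and we prove nothing for $n=3$. Note that Theorem \ref{ext} excludes closed smooth Levi-flat hypersurfaces in $\C\mathrm P^{n-1}$, because every leaf of the cone over such a hypersurface approaches the vertex. For $n\ge4$ this is Siu's theorem \cite{Si}, and the case $n=3$ would contain the much harder problem in $\C\mathrm P^2$.

\section{Local analysis of Levi-flat cycles.}

Throughout, $m=n-1\ge3$. By the \emph{maximum principle} we mean that a strictly plurisubharmonic function has no local maximum on a complex curve, singular or not. It has the following consequence.
\begin{enumerate}
\item[(MP)] If $P$ is compact and polynomially convex, a bounded closed subset of $\C^n\setminus P$ that contains a germ of a complex curve through each of its points is empty.
\end{enumerate}

\subsection{Families of complex hypersurfaces.}
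Let $\cE$ be the sheaf of smooth functions of several complex variables and one real variable that are holomorphic in the former. A \emph{family} on $D\subset\C^n$ is a function $F\in\cE(D\times I)$, with $I$ an interval, such that $F_t\ne0$ on $\{F=0\}$ and $\{F=\p_zF=0\}$ has dimension at most $n-3$ for each $t$. Its \emph{leaves} $V_t$ are reduced and normal, hence locally irreducible. At a point where $F=0\ne\p_zF$, the family defines a germ of a smooth Levi-flat hypersurface. Conversely, every such germ is a union of graphs $w=f(z,t)$ with $f\in\cE$ and $f_t\ne0$. We call $V_0$ the \emph{central leaf} of a sheet.

\begin{Lem}\label{sheet}
Let $H$ be a sheet at $0$ and $B$ a small ball about $0$. For small $t$, the sets $V_t\cap B$ are disjoint and connected, and they are smooth except possibly at $0\in V_0$. Integration over $H$ defines a closed current of finite mass.
\end{Lem}

\begin{proof}
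Normalize $F_t(0,0)=1$. Then $\Re F$ increases in $t$, so the leaves are disjoint. By formal preparation, the Taylor series of $F$ is a unit times $t-g(z)$, where $g$ is a unit times $F(\cdot,0)$. The ideal $(g,\p g)$ has finite codimension, and a power of $g$ lies in $(\p g)$. So $(F,\p_zF)=(t-g,\p g)$ contains all monomials of some degree $k$ in $\C[[z,t]]$. On $\{F=\p_zF=0\}$ this gives $|(z,t)|^k=O(|(z,t)|^{k+1})$, so this set is at most the origin. The link $V_0\cap\p B$ is a connected transversal intersection, and hence so is $V_t\cap\p B$. Every component of $V_t\cap\overline B$ meets $\p B$, which proves connectedness.

Solve $\Re F(z,\tau(z))=0$. Then $H$ is the zero set of $\Im F(z,\tau(z))=\Im F(z,0)+O(|z|^{d+1})$, where $d$ is the order of $F(\cdot,0)$. By Rolle's theorem, the real lines in $2n$ independent generic directions meet $H$ in at most $d$ points. So $H\cap\{|z|<\eta\}$ has volume $O(\eta^{2n-1})$, and cutting off near $0$ shows that the current is closed.
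\end{proof}

\subsection{The space of germs.}
Let $\cG$ be the set of germs of smooth oriented Levi-flat hypersurfaces, and let $\pi\colon\cG\to\C^n$ give the base point. The germs of one hypersurface form a chart. Thus $\cG$ is a non-Hausdorff manifold foliated by complex manifolds. Its leaves always carry their intrinsic topology, and a \emph{plaque} is a small piece of a leaf. The \emph{leaves over} $U$ are those of $\pi^{-1}(U)$, and a union of them is called \emph{saturated}.

Suppose that two hypersurfaces $w=f(z,t)$ and $w=f'(z,t')$ over a connected base agree near one point with $t=0$. By the identity theorem, $f(z,t)=f'(z,t'(t))$ for all $z$ and small $t$. Hence the leaves of $\cG$ are Hausdorff.

For a family $F$ on $D$, let $\cG(F)$ be the open set of germs that it defines, with both orientations. If a germ is defined by $F$ at a point of $V_t$, then so are all germs of its leaf over $D$. Indeed, a plaque sharing an open set with $V_t$ lies in $V_t$, and it lies in the regular part by local irreducibility. So $\cG(F)$ is saturated.

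\subsection{Cycles and chains.}
For a sheet or half-sheet $H$, let $\mu_H$ be the function on $\cG$ equal to $\pm1$ on the germs of $\pm H$ and to $0$ elsewhere. A \emph{cycle} on $U$ is a function $\mu\colon\pi^{-1}(U)\to\Z$ which, near each $x\in U$, has the form
\begin{equation}\label{rep}
\mu=\sum n_j\mu_{H_j},
\end{equation}
with finitely many sheets $H_j$ at $x$. We always take $n_j\ne0$, and $H_i\ne\pm H_j$ for $i\neq j$. Cycles form a sheaf of groups $\cZ$. Put $\cX=\{\mu\ne0\}$. The support of $\mu$ is the closure of $\pi(\cX)$.

\begin{Lem}\label{cyc}
Let $\mu$ be a cycle on $U$.
\begin{enumerate}
\item[(a)] $\mu$ is constant on each leaf over $U$.
\item[(b)] In \eqref{rep}, $\mu=n_j$ on the germs of $H_j$ along its central leaf near $x$.
\item[(c)] If $x$ is not singular, all germs in $\cX$ near $x$ belong to finitely many smooth hypersurfaces whose germs at $x$ are in $\cX$.
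\item[(d)] If $\cU\subset\pi^{-1}(U)$ is open and saturated, the closure of $\pi(\cX\setminus\cU)$ in $U$ contains a germ of a complex hypersurface through each of its points. In particular this holds for the support.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) follows from \S2.2. Suppose that $\pm H_i$ and $H_j$ have the same germ at a point near $x$ on the central leaf of $H_j$. By Lemma \ref{sheet}, each leaf of $H_j$ with small $t$ is then a leaf of $H_i$. The central leaves correspond, being the only ones through $x$. So $H_j=\pm H_i$, which gives (b) and (c).

For (d), let $\xi_k\in\cX\setminus\cU$ and $\pi(\xi_k)\to x$. We may assume that $\xi_k$ is a germ of one sheet $\pm H_j$ on a leaf $V_{t_k}$, with $t_k\to0$. All its germs along $V_{t_k}\cap B$ lie outside $\cU$, and hence so do its germs along $V_0$. The latter are in $\cX$ by (b).
\end{proof}

By (b), the expression \eqref{rep} is unique up to order and orientations. So a cycle defines a closed current, and its singular points form a discrete set. For $U$ disjoint from $\Sigma$, a \emph{chain with boundary $S$} on $U$ is a cycle on $U\setminus S$ which near each point of $S\cap U$ equals $\mu_A+\nu$, with $A$ a half-sheet and $\nu$ a cycle. Since $S\cap U$ contains no plaque, $\nu$ is determined by its values off $S$.

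\subsection{A continuation lemma.}
We use the bumping method \cite{AG} in the following form; compare \cite[Proposition 2.7.2]{KS}.

\begin{Lem}\label{sweep}
Let $\cS$ be a sheaf of sets on a metrizable space $Y$, and let $f\colon Y\to\R$ be continuous with $\{f\le a\}$ compact. Suppose that, whenever $f(q)<a$, the restriction
\begin{equation}\label{bij}
\cS_q\longrightarrow\varinjlim_{U\ni q}\cS\big(U\cap\{f<f(q)\}\big)
\end{equation}
is bijective. Then $\cS$ has exactly one section over $\{f<a\}$.
\end{Lem}

\begin{proof}
Let $c\le a$. If two sections over $\{f<c\}$ differ, then $f$ attains a minimum on the set where their germs differ. This contradicts injectivity. There is a section over the empty set, so there is a largest $c\le a$ for which a section exists. If $c<a$, its unique extensions at the points of $\{f=c\}$ form a section over the compact set $\{f\le c\}$. This extends to a neighbourhood, and hence to some $\{f<c+\eps\}$, a contradiction.
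\end{proof}

\section{On immersed complex hypersurfaces of bounded geometry.}

Let $\iota\colon X\to\C^m$, $m\ge3$, be a holomorphic immersion of a manifold of dimension $m-1$. Call $x\in X$ \emph{$r$-regular} if $\iota$ maps a neighbourhood of $x$ biholomorphically onto a graph of slope at most $1$ over the ball of radius $r$ about $\iota x$ in the tangent hyperplane. The point of the next result is that its conclusion does not involve $r_0$.

\begin{Pro}\label{two}
Let $0<r_0\le r\le1$. Suppose that all points with $|\iota|\le3$ are $r_0$-regular and all points with $1\le|\iota|\le3$ are $r$-regular. Put $s=10^{-4}r$. Then $\iota$ embeds each component $X'$ of $\{|\iota|<s\}$ as a closed submanifold of the ball of radius $s$, and every loop in $X'$ is contractible in $X$.
\end{Pro}

\begin{proof}
The second assertion follows from the first, applied to the universal cover of $X$. Let $d$ be the induced Riemannian distance on $X$, and let $X_1$ be the component of $\{|\iota|<3\}$ containing $X'$.

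\emph{An exhaustion.} Take a maximal $r_0/10$-separated subset of $X_1$. The balls of radius $r_0/5$ about its points have bounded overlap and carry a partition of unity $\chi_i$ on $X_1$ with uniformly bounded $C^2$ norms. Let $d_i$ be the distance from $i$ to a fixed vertex in the nerve of this cover. Then $\psi=\sum d_i\chi_i\ge0$ has bounded Levi form, and its sublevel sets are relatively compact in $X$.

\emph{A function of two points.} Put $\varphi=|\iota x|^2+|\iota y|^2$ and
$$W=\{(x,y)\in X_1\times X_1:\ |\iota x-\iota y|<r/2,\ \varphi<9\},$$
$$f_0=\log|\iota x-\iota y|-\varphi,\qquad f=f_0+\eps\big(\psi(x)+\psi(y)\big).$$
The Levi form of $\log|\iota x-\iota y|$ is pulled back from $\C\mathrm P^{m-1}$. Its kernel therefore has dimension at least $(2m-2)-(m-1)\ge2$. So for all small $\eps>0$, each $q\in W$ with $\iota x\ne\iota y$ lies on a germ of a complex surface on which $-f$, $-f_0$ and $\varphi$ are strictly plurisubharmonic.

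It follows that $q$ has arbitrarily small neighbourhoods in which $\{f<f(q)\}$ is nonempty and connected. This is clear if $df(q)\ne0$. Otherwise the Hessian has at least two negative eigenvalues, and we choose real coordinates $(v,v')$, $v\in\R^2$, in which $f$ is strictly concave in $v$. For a small disc $D$ and a much smaller ball $B$, we have $f<f(q)$ on the connected set $\p D\times B$. Every point of $D\times B$ is joined to this set by a segment along which $f$ does not increase.

\emph{Continuation.} Let $T=\{d(x,y)\le2|\iota x-\iota y|\}$, a closed set. If $x$ is $r'$-regular and $d(x,y)<r'$, then $y$ lies on the graph through $x$, so $(x,y)\in T$. Hence the indicator function $1_T$ is locally constant on $W$ where $|\iota x-\iota y|<r_0/2$, and also where $|\iota x|>1$. Put
$$b=\log(r_0/2)-10,\qquad a=\log(r/4)-6,$$
$$G=\{f_0<b\}\cup\{\varphi>5\}\subset W,\qquad Y=\{f_0\ge b-1,\ \varphi\le6\}\subset W.$$
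Then $1_T$ is locally constant near $\overline G\cap W$. The set $Y\cap\{f\le a\}$ is compact, because on it $|\iota x-\iota y|\le r/4$ and $\psi$ is bounded.

Let $\cS$ be the sheaf on $Y$ of locally constant functions that equal $1_T$ on $G$. The map \eqref{bij} is trivially bijective on $G$. It is bijective off $\overline G$ by the connectedness just proved. At $q\in\p G$ we need in addition that $\{f<f(q)\}$ meets $G$ arbitrarily near $q$. Now $G\supset\{\theta<\theta(q)\}$ for $\theta=f_0$ or $\theta=-\varphi$. On the surface through $q$, the zero set of the Levi polynomial of $\theta$ contains a curve. Off $q$ this curve lies in $G$, and $f$ has no local minimum on it. This is what was needed.

Lemma \ref{sweep} now gives a locally constant function on $W\cap\{f<a\}$ which equals $1_T$ on $G$. Join $x,y\in X'$ by a path $y_\lambda$ in $X'$. Since $\log2s<a$, the path $(x,y_\lambda)$ lies in $\{f<a\}$ if $\eps$ is small. So our function equals $1$ at $(x,y)$. Therefore
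$$x,y\in X',\quad|\iota x-\iota y|<e^b\quad\Longrightarrow\quad d(x,y)\le2|\iota x-\iota y|.$$
Thus $\iota$ is injective on $X'$. A sequence in $X'$ whose image converges in the ball is a Cauchy sequence, and it converges by $r_0$-regularity. So $\iota$ is proper.
\end{proof}

\section{On the extension of Levi-flat cycles.}

In this section we prove Theorem \ref{ext}. Uniqueness follows from Lemma \ref{cyc}(d) and the maximum principle. Let $\mu$ be the given cycle, $\cX=\{\mu\ne0\}$ and $K=\{\rho\le0\}$.

\subsection{Choice of coordinates.}
Choose coordinates $(z_1,z')$ centred at $p$, with $z_1$ the Levi polynomial of $\rho$. Then $K\subset\{\Re z_1\le-\kappa|z|^2\}$ for some $\kappa>0$. This persists if we add to $z_1$ a small holomorphic quadratic form in $z'$. The singular points of $\mu$ are countable, and $\cX$ is covered by the germs of countably many smooth hypersurfaces. By Sard's theorem we may therefore assume that, off the origin, $\Pi_0=\{z_1=0\}$ contains no singular point and is transversal to all germs in $\cX$. Note that a complex hypersurface transversal to a Levi-flat one is transversal to its leaves. After a dilation, everything is defined near $\{|z_1|\le1,\ |z'|\le4\}$.

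Call a hyperplane $\Pi=\{z_1=\ell(z')\}$ \emph{admissible} if, over $|z'|\le4$, it misses $K$ and the singular points and is transversal to all germs in $\cX$. Through each point $(0,b')$ with $0<|b'|<1$ there are admissible hyperplanes arbitrarily close to $\Pi_0$. Indeed, if $\ell_0$ is affine with $\ell_0(0)=1$ and $\ell_0(b')=0$, then $\{z_1=\eps\ell_0\}$ misses $K$ for small $\eps>0$. Almost every nearby hyperplane through $(0,b')$ is admissible, again by Sard's theorem.

\subsection{The leaves of a slice.}

\begin{Lem}\label{slice}
There is $s>0$ with the following property. Let $X$ be a leaf of $\cX\cap\pi^{-1}(\Pi_0)$, and let $0<\alpha<\beta<s$ be regular values of $|z'|$ on $X$. Then every component $Y$ of $X\cap\{\alpha\le|z'|\le\beta\}$ is compact, $\pi$ is injective on $Y$, and all loops in $Y$ have trivial holonomy in $\cG$.
\end{Lem}

\begin{proof}
Let $\Pi$ be admissible and close to $\Pi_0$, and identify it with $\C^m$ by $z'$. By Lemma \ref{cyc}(a),(c) and compactness, the leaves of $\cX\cap\pi^{-1}(\Pi)$ over $|z'|<4$ satisfy the hypotheses of Proposition \ref{two}. The number $r_0$ depends on $\Pi$. The number $r$ does not, since transversality holds on the compact set $\Pi_0\cap\{1\le|z'|\le3\}$. Take $s=10^{-4}r$.

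Move points inside the leaves of $\cX$, orthogonally to the slices, so that they lie over $\{z_1=\theta\ell(z')\}$ at time $\theta\in[0,1]$. If $\ell$ is small, depending on $\alpha$ and $\beta$, this flow and its inverse are defined over a neighbourhood of $\{\alpha\le|z'|\le\beta\}$ and move points arbitrarily little. So the flow carries $Y$ homeomorphically onto a closed subset of one component $X'$ as in Proposition \ref{two}, lying over a compact subset of the ball. Hence $Y$ is compact, and its loops are contractible in their leaf of $\cG$.

If two points of $Y$ lie over the same point, choose $\Pi$ through that point. The flow fixes both of them, and $\pi$ is injective on $X'$, so they coincide.
\end{proof}

\subsection{Construction of families.}
Let $\Gamma=\Pi_0\cap\{|z'|=s/2\}$.

\begin{Lem}\label{fam}
Every $\xi\in\cX$ over $\Gamma$ is defined, at a point of $V_0$, by a family $F$ on a neighbourhood of $\Pi_0\cap\{|z'|\le s/2\}$. The slice $V_0\cap\Pi_0$ has finitely many singular points. If $F(0,0)=0$, then $F$ defines a sheet at $0$.
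\end{Lem}

\begin{proof}
Take $Y\ni\xi$ as in Lemma \ref{slice}, with $\alpha<s/2<\beta$. By the maximum principle $Y\cap\{|z'|=\beta\}$ is nonempty. Let $L$ be one of its components. The germs along $L$ glue to an embedded Levi-flat hypersurface near $\pi(L)$. Since the holonomy is trivial, its foliation is given by a submersion $t$ vanishing on $\pi(L)$. The map $(z_1,|z'|,t)$ is then a fibration near $\pi(L)$. So the graph of $t$ is a closed submanifold of $\Delta\times R\times I$, where $\Delta\ni0$ is a small disc, $R=\{\beta-\delta<|z'|<\beta+\delta\}$ is a thin shell, and $I\ni0$ is an interval. For fixed $(z_1,t)$ it is a smooth connected hypersurface in $R$. Its local equations, of the form $w-f(z,t)$, are multiplicative Cousin data for $\cE$.

As $m\ge3$, we have $H^1(\Delta\times R,\cO)=0$ \cite{AG}. So $\db$ maps the smooth functions onto the closed $(0,1)$-forms. A surjection of Fr\'echet spaces remains surjective on smooth functions of $t$ with values in them. Hence $H^1(\Delta\times R\times I,\cE)=0$. Also $H^2(R,\Z)=0$. The Cousin problem therefore has a solution $F$, which extends in $\cE$ to $|z'|<\beta+\delta$ by Hartogs' theorem.

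Fix $(z_1,t)$. The analytic sets $\{F=F_t=0\}$ and $\{F=\p_{z'}F=0\}$ miss $R$, so they are finite. The first is defined by two equations in $\C^m$, so it is empty. Thus $F$ is a family. It defines the germs in $L$ at points of $V_0$, and by \S2.2 the same holds for all of $Y$.

It remains to exclude a curve of singular points of $V_0$ through $0$. On such a curve $z_1$ is not constant, so the curve contains a point $x$ with $\Re x_1>0$. The slice $V_0\cap\{z_1=x_1\}$ misses $K$. It is normal, and it is connected because all its components meet $R$. By Lemma \ref{cyc}(a), the germs of $F$ along its regular part lie in $\cX$. So the irreducible germ of $V_0$ at $x$ shares open sets arbitrarily near $x$ with leaves of the sheets of $\mu$ at $x$. It is therefore the central leaf of one of these sheets, and its singularity is isolated. This is a contradiction.
\end{proof}

\subsection{End of the proof.}
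Shrink the interval of each family of Lemma \ref{fam} so that $F(0,t)\ne0$ for $t\in\overline I\setminus\{0\}$. By Lemma \ref{cyc}(c), finitely many sets $\cG(F)$ cover the part of $\cX$ over a neighbourhood of $\Gamma$. Let $\cU$ be their union. In $\{|z_1|<\delta,\ |z'|<s/2+\delta\}\setminus K$, with $\delta$ small, let $Z$ be the closure of $\pi(\cX\setminus\cU)$. It misses $\{|z'|=s/2\}$. If $x\in Z$ and $|x'|<s/2$, then $\rho$ attains a maximum on the compact set
$$Z\cap\{z_1=x_1,\ |z'|\le s/2,\ \rho\ge\rho(x)\}.$$
This contradicts Lemma \ref{cyc}(d) and the maximum principle. Hence all germs in $\cX$ near $0$ belong to finitely many distinct sheets $\pm H_j$ at $0$.

Let $V^j$ be the central leaf of $H_j$. In a small ball about $0$, the set $V^j\cap\Pi_0\setminus\{0\}$ is connected and misses $K$. So $\mu$ has a constant value $n_j$ on the germs of $H_j$ along it. Put $\mu'=\mu-\sum n_j\mu_{H_j}$. By the proof of Lemma \ref{cyc}(b), $\mu'$ vanishes on these germs. We claim that $\mu'=0$ near $0$.

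Otherwise there are germs $\xi_k$ of one sheet $H_j$, on leaves $V_{t_k}$, such that $\mu'(\xi_k)\ne0$ and $x_k=\pi(\xi_k)\to0$. Fix a small sphere about $0$. By the maximum principle for $\rho$, the component of $x_k$ in $V_{t_k}\cap\{z_1=z_1(x_k)\}\setminus K$ reaches this sphere. Move $\xi_k$ there, which does not change $\mu'(\xi_k)$. By Lemma \ref{cyc}(c), a subsequence converges to a germ $\xi$ over $\Pi_0$ with $\mu'(\xi)\ne0$, whose plaque lies in $V^j$. Now $\xi$ is a germ of some $\pm H_i$. The corresponding leaf of $H_i$ contains $V^j$, and hence the origin, so it is $V^i$. Then $\mu'(\xi)=0$, a contradiction. Theorem \ref{ext} is proved.\qed

\section{On existence and uniqueness away from the complex points.}

In this section $P$ is compact and polynomially convex, possibly empty.

\subsection{Global consequences of the extension theorem.}
A \emph{torsor} under a sheaf of abelian groups $\cA$ is a sheaf of sets with an action of $\cA$ that is locally isomorphic to $\cA$. Torsors are classified by $H^1(\cdot,\cA)$.

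\begin{Pro}\label{tors}
{\rm(a)} A cycle on $\C^n\setminus P$ with bounded support is zero.

{\rm(b)} Let $\cA$ be $\cZ$, or a subsheaf of groups preserved by the extension of Theorem \ref{ext}. Let $\cT$ be an $\cA$-torsor on $\C^n\setminus P$ with a section $\sigma$ near infinity. Then $\cT$ has a global section equal to $\sigma$ near infinity.
\end{Pro}

\begin{proof}
Part (a) follows from Lemma \ref{cyc}(d) and (MP).

For (b), take balls $P\subset B\Subset B'$ about $0$ such that $\sigma$ is defined near $\C^n\setminus B$. By \cite[Theorem 3.1]{Fo}, a holomorphic function without critical points near a polynomially convex compact set is a uniform limit on it of entire functions without critical points. Apply this to $P\cup\{x\}$, where $x\notin P$. We get an entire function $g$ without critical points such that $\Re g<0$ on $P$ and $\Re g(x)>0$. For small $\eps>0$, the function $\rho=\Re g+\eps|z|^2$ is negative on $P$ and has no critical point in $\overline{B'}$.

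Let $\cS$ be the sheaf on $\overline{B'}\setminus P$ of sections of $\cT$ that equal $\sigma$ off $\overline B$, and let $f=-\rho$. The map \eqref{bij} is trivially bijective off $\overline B$, and it is bijective in $B$ by Theorem \ref{ext}. At $q\in\p B$ we show that both of its sides reduce to $\sigma$. By Theorem \ref{ext} it suffices to see that a cycle near $q$ which vanishes on $\{\rho>\rho(q)\}\setminus\overline B$ is zero near $q$. If not, its support contains a complex hypersurface through $q$. Intersect it with the zero sets of the Levi polynomials of $\rho$ and $|z|^2$. As $n\ge4$, the intersection contains a curve, and off $q$ this curve lies in $\{\rho>\rho(q)\}\setminus\overline B$. This is a contradiction.

Lemma \ref{sweep} gives a section over $\{\Re g>0\}$ equal to $\sigma$ off $\overline B$. The sections obtained from $g$ and $g'$ differ by a cycle on $\{\Re g>0,\ \Re g'>0\}$. Its support meets each set $\{g=c,\ g'=c'\}$ in a compact union of germs of curves, which is empty by (MP). So the sections glue.
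\end{proof}

\subsection{The foliation by CR orbits.}
Let $P\supset\Sigma$. The orbits of $S\setminus P$ are immersed submanifolds, and their dimension is lower semicontinuous \cite{Su}. Those of dimension $2n-4$ are complex manifolds and form a closed set, which is empty by (MP). So if no orbit is open, all orbits have dimension $2n-3$. They are then the leaves of a smooth foliation $\cF$ with $HS\subset T\cF$.

Under (i) and (iii) of the introduction, every local orbit has dimension $2n-3$. It then coincides with the local orbits of its nearby points, so the local orbits glue to immersed hypersurfaces of $S$. Thus (i) and (iii) imply condition (a) of Theorem \ref{main}.

\subsection{Half-sheets.}
Assume that no orbit is open. We now consider only half-sheets whose Levi foliation induces $\cF$ on $S$. Near $q\in S\setminus P$, write $S$ as a graph $w=h(z)$, $z\in\C^m$, and identify its points with their projections. Define $\cF$ by a submersion $t(z)$ with $t(q)=0$. The condition $HS\subset T\cF$ means that
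\begin{equation}\label{sigma}
\db h=\sigma\,\db t,\qquad\sigma\ne0.
\end{equation}
So $h$ is a CR function on each hypersurface $\{t=\tau\}$, and the complex span of $T\cF$ is the graph of $\p h-\sigma\,\p t$. Put $\Omega^\pm=\{(z,\tau):\pm(\tau-t(z))\ge0\}$. The half-sheets are exactly the sets
$$\{(z,f(z,\tau)):(z,\tau)\in\Omega^\pm\},$$
where $f$ is smooth on $\Omega^\pm$, holomorphic in $z$, and equal to $h$ on $\{\tau=t(z)\}$. Note that $f_\tau=\sigma\ne0$ on the boundary. There is at most one such $f$ on each side, and $h$ determines its Taylor series at the boundary. Hence two half-sheets at $q$ coincide or fit together to a smooth sheet. In both cases their difference is a cycle without singular points.

\begin{Lem}\label{half}
There is a half-sheet at every point of $S\setminus P$.
\end{Lem}

\begin{proof}
The points without a half-sheet form a closed subset of $S\setminus P$. Suppose that it is not empty. Then some strictly plurisubharmonic function $\rho$ on $\C^n$ attains its maximum over this set, at a point $q$.

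Extend the CR function $h$ from $\{\tau=t(z)\}$ to a function $\tilde h(z,\tau)$ such that $\db_z\tilde h$ vanishes to infinite order there. On a small ball about $q$, solve $\db_zv=1_{\Omega^+}\db_z\tilde h$ smoothly in $(z,\tau)$. Then $v^+=\tilde h-v$ and $v^-=-v$ are holomorphic in $z$ on $\Omega^+$ and $\Omega^-$ respectively, and $v^+-v^-=h$ on the common boundary. So there is a half-sheet over $\Omega^\pm$ at a point $q'\in\{t=0\}$ if and only if $v^\mp$ extends in $\cE$ across $(q',0)$.

The germs of $v^-$ at the points $(z,0)$ with $t(z)>0$ lie in one component of the \'etale space of $\cE|_{\tau=0}$. This component is a Riemann domain over $\C^m$. By the Cauchy formula, sections of $\cE|_{\tau=0}$ extend from Hartogs figures, so the domain is pseudoconvex. By Oka's theorem it is a domain of holomorphy. Let $d(z)$ be the distance to its boundary from the germ of $v^-$ at $(z,0)$. Let $e$ be the unit normal to $\{t=0\}$ at $q$ pointing into $\{t>0\}$. If $d(q+\eps e)>\eps$ for a small $\eps>0$, then $v^-$ extends across $(q,0)$. The same applies to $v^+$, with the sides exchanged.

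Suppose first that $\{t=0\}$ contains no complex hypersurface through $q$. By Tr\'epreau's theorem \cite{Tr}, all functions holomorphic on one of its sides, say $\{t>0\}$, extend across $q$. Apply this to a function having our Riemann domain as its domain of existence. We get $d(q+\eps e)>\eps$ for small $\eps$.

Otherwise we propagate along a curve, as in \cite{HT}. Take a small holomorphic disc $\gamma$ in $\{t=0\}$ centred at $q$. Its lift to $S$ is holomorphic, so $\rho>\rho(q)$ at some boundary point $q'$. There is a half-sheet at $q'$, say over $\Omega^+$. Then, with $c>0$ independent of $\eps$, we have $d\ge c\eps$ on $\gamma+\eps e$, and $d\ge c$ on a fixed arc of its boundary. Since $-\log d$ is plurisubharmonic, $d(q+\eps e)\ge c\eps^{1-\alpha}$ for some $\alpha>0$. This exceeds $\eps$ when $\eps$ is small.

In both cases there is a half-sheet at $q$, a contradiction.
\end{proof}

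\begin{proof}[Proof of Theorem \ref{hull}]
Suppose that no orbit is open. By Lemma \ref{half} and the remarks before it, the local chains with boundary $S$ that induce $\cF$ form a $\cZ$-torsor on $\C^n\setminus P$. It has the section $0$ near infinity, and Proposition \ref{tors}(b) gives the required chain.

Conversely, suppose that a chain exists, and let $A$, $A'$ be half-sheets from two overlapping local expressions. Then $\nu=\mu_A-\mu_{A'}$ is a cycle. Suppose that $H_qA\ne H_qA'$ at some $q\in S$, which we may take to be nonsingular for $\nu$. By Lemma \ref{cyc}(c) there is a germ at $q$ with $\nu\ne0$ and complex tangent space $H_qA$. By Lemma \ref{cyc}(a) its whole plaque lies in $A$. This forces $H_qA\subset T_qS$, which is impossible since $q\notin\Sigma$.

So the half-sheets induce a single foliation of $S\setminus P$, and its leaves contain the orbits. Hence no orbit is open, and this foliation is $\cF$. Any two solutions therefore differ by a cycle, which is zero by Proposition \ref{tors}(a).
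\end{proof}

\section{On the behaviour at the complex points.}

Now let $\Sigma$ have zero length. It is polynomially convex, as are its compact subsets. Indeed, for $x\notin\Sigma$, a generic affine function vanishing at $x$ maps $\Sigma$ to a subset of $\C\setminus\{0\}$ of zero length, which does not separate the plane. Also, almost every sphere with a given centre misses $\Sigma$.

Assume condition (a) of Theorem \ref{main} and fix $p\in\Sigma$. Choose affine coordinates such that $p=0$ and $S$ is locally the graph $w=h(z)$, with $dh(0)=0$.

\subsection{Horizontal cycles.}
Call a germ in $\cG$ \emph{horizontal} if its plaques are graphs $w=f(z,\tau)$ with $|\p_zf|<1$. For an open set $\cU\subset\cG$ invariant under change of orientation, let $\cZ_\cU$ be the sheaf of cycles without singular points such that $\cX\subset\cU$. Its stalk at $x$ is the free abelian group on the germs in $\cU$ at $x$, taken up to orientation. We write $\cZ^0$ when $\cU$ consists of all horizontal germs.

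The extension of Theorem \ref{ext} preserves $\cZ^0$. Indeed, let $V_0$ be the central leaf of a sheet of the extended cycle. By Lemma \ref{cyc}(b), it is horizontal in $\{\rho>0\}$. So $V_0\cap\{F_w=0\}$ lies in $\{\rho\le0\}$, and it is empty near the centre by the maximum principle. Thus $V_0$ is a smooth graph. Its slope is less than $1$ on a punctured curve through the centre, and hence at the centre too.

\begin{Lem}\label{van}
For every ball $U\subset\C^n$ we have $H^k_c(U,\cZ^0)=0$ for $k<m$.
\end{Lem}

\begin{proof}
Let $\cG^0$ be the set of horizontal germs over $U$. Its leaves are Riemann domains over $\C^m$. They are pseudoconvex, because $f(z,\tau)$ extends from Hartogs figures and the conditions $f_\tau\ne0$, $|\p_zf|<1$, $(z,f)\in U$ persist. Let $d(\xi)$ be the distance from $\xi$ to the boundary of its leaf. Then $d$ is bounded and lower semicontinuous on $\cG^0$, and $-\log d$ is plurisubharmonic on the leaves. For a smooth function $\varphi(z)$, consider the open set $\cU_\varphi=\{-\log d+\varphi<0\}$.

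For $\varphi=|z|^2-\lambda$, this set is empty if $\lambda\ll0$ and exhausts $\cG^0$ as $\lambda\to\infty$. Cohomology with compact supports commutes with direct limits, so we may fix $\lambda$. Then $d>3\delta:=e^{-\lambda}$ on the set in question. By subtracting small multiples of a partition of unity, one term at a time, we reach this set from the empty set in finitely many steps
$$\cU=\cU_\varphi\subset\cU'=\cU_{\varphi'}.$$
Here $\varphi\ge\varphi'$ are plurisubharmonic on the projection of $U$, and $\varphi-\varphi'$ is supported in a ball $B\subset\C^m$ of radius $\delta$. It suffices to show that vanishing for $\cZ_\cU$ implies vanishing for $\cZ_{\cU'}$.

Call a \emph{box} the set of germs, with both orientations, of an embedded horizontal hypersurface $w=f(z,\tau)$, $(z,\tau)\in B\times I$, in $U$. Since $d>3\delta$, the boxes cover $\cU'\setminus\cU$. By the identity theorem, two boxes intersect in a union of entire plaques $B\times\{\tau\}$. The sheaf $\cZ_{\cU'}$ is the direct limit of the sheaves $\cZ_{\cU\cup(\cU'\cap N)}$, where $N$ runs over the finite unions of boxes.

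Adding one box to $N$ enlarges this sheaf. The quotient is the constant sheaf $\Z$ on a locally closed subset $E$ of the new hypersurface $B\times I$, extended by zero. Each fibre $E_\tau$ is empty or equals $\Omega'\setminus\Omega$, where
$$\Omega=\{z\in B:-\log d+\varphi<0\},\qquad\Omega'=\{z\in B:-\log d+\varphi'<0\}.$$
Both sets are pseudoconvex. Also $\Omega$ is Runge in $\Omega'$, being a sublevel set of a continuous plurisubharmonic function. For such a pair, $H_j(\Omega',\Omega;\Z)=0$ for $j>m$ \cite{AN}. By duality, $H^k_c(E_\tau,\Z)=0$ for $k<m$. The Leray spectral sequence with compact supports for $E\to I$ then gives $H^k_c(E,\Z)=0$ for $k<m$. The long exact sequence and induction on the number of boxes finish the proof.
\end{proof}

\subsection{A horizontal solution and its volume.}

\begin{Pro}\label{hor}
For some neighbourhood $U_1$ of $p$ there is a chain $\mu^0$ on $U_1\setminus\Sigma$ with boundary $S$, inducing $\cF$, which has no singular points and only horizontal germs.
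\end{Pro}

\begin{proof}
By \eqref{sigma}, the slope of a half-sheet along $S$ is $|\p h-\sigma\,\p t|\le|\p h|+|\db h|$. This is less than $1$ near $p$. Take a small ball $U$ about $p$ with $\p U\cap\Sigma=\emptyset$. The local chains of the required kind form a $\cZ^0$-torsor $\cT$ on a neighbourhood of $\overline U$, minus $\Sigma$. Consider the exact sequence
$$H^1(\overline U,\cZ^0)\to H^1(\p U,\cZ^0)\to H^2_c(U,\cZ^0).$$
The last group vanishes by Lemma \ref{van}, since $m\ge3$. So there is a torsor $\cT'$ on a full neighbourhood of $\overline U$ which is isomorphic to $\cT$ near $\p U$.

The torsor of local isomorphisms $\cT'\to\cT$ is trivialized near $\p U$. Extend it trivially outside $U$, and apply Proposition \ref{tors}(b) with $P=\Sigma\cap U$. We find that $\cT'\cong\cT$ on $U\setminus\Sigma$. Since $\cT'$ has a section on a neighbourhood $U_1$ of $p$, the torsor $\cT$ has one on $U_1\setminus\Sigma$.
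\end{proof}

\begin{Pro}\label{vol}
The chain $\mu^0$ has finite volume near $p$.
\end{Pro}

\begin{proof}
Let $\Sigma'\subset\C^m$ be the projection of the part of $\Sigma$ near $p$. Choose a small $\delta>0$ and a small ball $B\subset\C^m$ about $0$ such that $|h|<\delta$ on $\overline B$ and $\p B\cap\Sigma'=\emptyset$. Let $\chi(w)\ge0$ be smooth, equal to $1$ for $|w|\le\delta$ and to $0$ for $|w|\ge2\delta$. For $z\in\overline B\setminus\Sigma'$ put
$$\Lambda(z)=\int\chi(w)\,|\mu^0|\,|dw|,$$
where the integral is over the unoriented germs above $\{z\}\times\C$. Locally in $z$, the contributing germs belong to finitely many hypersurfaces $w=f(z,\tau)$ and to one half-sheet. A plaque contributes $\chi(f)|f_\tau|\,d\tau$ times a bounded multiplicity, which changes along the plaque only at the boundary of the half-sheet. So $\Lambda$ is continuous. Since the slopes are less than $1$, the volume of $\mu^0$ in $B\times\{|w|<\delta\}$ is at most $\sqrt2\int_B\Lambda$. We show that $\Lambda$ is essentially bounded.

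Let $L$ be an affine complex $2$-plane and $z_0\in L\cap B\setminus\Sigma'$. Use the notation of \S5.3 at $z_0$, with the half-sheet over $\Omega^+$, say. The zero set of the Levi polynomial of $t|_L$ at $z_0$ is smooth or contains a line through $z_0$. So there is a holomorphic disc $\gamma$ in $L$, with $\gamma(0)=z_0$ and $v=\gamma'(0)$ a unit vector, such that
$$t(\gamma(\zeta))=\p\db t(v,\bar v)\,|\zeta|^2+O(|\zeta|^3).$$
Since $\db t(\bar v)=0$, differentiating \eqref{sigma} gives $\sigma\,\p\db t(v,\bar v)=\p\db h(v,\bar v)$. The right side is bounded independently of $z_0$.

For small $r$, let $t^*$ be the maximum of $t\circ\gamma$ on $|\zeta|\le r$. Over this disc, remove the part $\{\tau\le t^*\}$ of the half-sheet from $\mu^0$, and let $\Lambda^*$ be the resulting integral. As $f_\tau(z_0,0)=\sigma(z_0)$, we have on the disc
$$|\Lambda-\Lambda^*|\le\int_{t(z)}^{t^*}|f_\tau|\,d\tau\le\big(|\p\db h(v,\bar v)|+o(1)\big)r^2.$$
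In $\Lambda^*$ the multiplicity of each plaque is constant over the disc. The function $\chi(f)|f_\tau|$ is plurisubharmonic in $z$ wherever $\chi$ is locally constant. The compact set $\overline B\times\operatorname{supp}d\chi$ misses $S$. So over it $\mu^0$ involves a fixed finite number of smooth hypersurfaces, whose contribution to the Laplacian of $\Lambda^*\circ\gamma$ is bounded. Hence there is a constant $C>0$, independent of $z_0$ and $L$, such that for all small $r$
$$\frac1{2\pi}\int_0^{2\pi}\Lambda(\gamma(re^{i\theta}))\,d\theta\ge\Lambda(z_0)-Cr^2.$$
The mean of $|\gamma|^2$ on this circle is at least $|z_0|^2+r^2$. So $\Lambda+2C|z|^2$ has no local maximum on $L\cap B\setminus\Sigma'$.

Since $m\ge3$ and $\Sigma'$ has zero length, almost every plane parallel to a given one misses $\Sigma'$. Therefore $\Lambda\le\max_{\p B}(\Lambda+2C|z|^2)$ almost everywhere in $B$.
\end{proof}

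\begin{proof}[Proof of Theorem \ref{main}]
The equivalence and the uniqueness are Theorem \ref{hull} with $P=\Sigma$. Let $\mu$ be the chain and $M$ its current. Fix $p\in\Sigma$ and a ball $U\Subset U_1$ about $p$ with $\p U\cap\Sigma=\emptyset$. Then $\nu=\mu-\mu^0$ is a cycle on $U_1\setminus\Sigma$.

Glue the trivial $\cZ$-torsors on neighbourhoods of $\overline U$ and of $\C^n\setminus U$ by adding $\nu$ near $\p U$. Proposition \ref{tors}(b), with $P=\emptyset$, gives $\nu=\nu'-\nu''$ near $\p U$. Here $\nu'$ is a cycle near $\overline U$, and $\nu''$ is a cycle with bounded support outside a slightly smaller closed ball. By Proposition \ref{tors}(a), $\nu''=0$. So $\nu-\nu'$, extended by zero outside $U$, is a cycle on $\C^n\setminus\Sigma$ with bounded support, and it vanishes as well.

Thus $\mu=\mu^0+\nu'$ on $U\setminus\Sigma$. By Propositions \ref{hor} and \ref{vol} and Lemma \ref{sheet}, $\mu$ has finite volume and finitely many singular points near $p$. By compactness the same holds globally. In particular $M$ is a rectifiable current on $\C^n$. So $dM-S$ is a flat chain of dimension $2n-2$ supported in $\Sigma$. Such a chain vanishes when its support has zero $(2n-2)$-dimensional measure \cite[4.1.20]{Fe}. Hence $dM=S$.
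\end{proof}

\end{document}
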